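\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem,tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\bX}{\boldsymbol X}
\newcommand{\roe}[1]{C^*_{\rm Roe}(#1)}
\newcommand{\cp}[1]{C^*_{\rm cp}(#1)}
\newcommand{\Klf}{K^{\rm lf}}
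\newcommand{\colim}{\varinjlim}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Every homomorphism is a coarse assembly map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every homomorphism of $\ZZ/2$-graded abelian groups is isomorphic to the coarse assembly map of a uniformly locally finite coarse space. If the groups are countable, this can be taken to be a metric space of bounded geometry. In particular, the coarse K-homology of a space and the K-theory of its Roe algebra can be prescribed independently.

We deduce that any two countable graded abelian groups are the kernel and the cokernel of the coarse assembly map of a connected Riemannian manifold of bounded geometry. The main step is to embed an arbitrary one-ended graph in a larger graph so as to induce an isomorphism in coarse K-homology and the zero map on the K-theory of Roe algebras.
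\end{abstract}

\subjclass[2020]{46L80, 19K56, 51F30, 46L85}
\keywords{Roe algebras; coarse geometry; coarse assembly map; expanders}

\maketitle

\section{Introduction}

The index of an elliptic operator on an open manifold lives in the K-theory of the Roe algebra \cite{Roe93}. This group has a topological counterpart, the coarse K-homology, and the two are related by the \emph{coarse assembly map}
\[
 \mu_{\bX}\colon KX_*(\bX)\longrightarrow K_*(\roe{\bX}).
\]
The coarse Baum--Connes conjecture \cite{HR95} predicted that $\mu_{\bX}$ is an isomorphism for every metric space of bounded geometry. Yu confirmed it for spaces of finite asymptotic dimension and for spaces that coarsely embed into Hilbert space \cite{Yu98,Yu00}.

Both halves of the conjecture are now known to fail. Higson, Lafforgue and Skandalis showed that $\mu_{\bX}$ is not surjective for certain expanders \cite{HLS}. The same was later proved for expanders of large girth \cite{WY12}, for certain asymptotic expanders \cite{KLVZ} and for certain warped cones \cite{KSV}. Very recently, preprints of OpenAI produced classes of infinite order in the kernel of $\mu_{\bX}$ \cite{OAI1} and of its maximal version \cite{OAI2}.

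The algebra itself is much better behaved. Mart\'inez and Vigolo gave a unified construction of Roe algebras of general coarse spaces, and showed that their K-theory is a functor in that generality \cite{MV}. They went on to prove that the Roe algebra of a bounded geometry metric space determines the space up to coarse equivalence \cite{MVrigid}. It therefore determines the coarse K-homology.

It is natural to ask how much of this survives the passage to K-theory. In other words, is some weaker form of the coarse Baum--Connes conjecture true for all spaces? The counterexamples above do not settle this. They exhibit particular classes in the kernel or outside the image of $\mu_{\bX}$, but they do not compute $K_*(\roe{\bX})$. For all they say, a non-zero kernel or cokernel might always be uncountable, or a rational isomorphism might always be an isomorphism. The purpose of this paper is to show that there is no restriction at all.

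\subsection{Assembly maps of coarse spaces}
Our main result is the following.

\begin{theorem}[cf.\ Section~\ref{sec:spaces}]\label{thm:main}
Let $\varphi\colon A_*\to B_*$ be a homomorphism of $\ZZ/2$-graded abelian groups. There are a coarsely connected, uniformly locally finite coarse space $\bX$ and a commutative diagram
\[
\begin{tikzcd}
 KX_*(\bX)\ar[r,"\mu_{\bX}"]\ar[d,"\cong"'] & K_*(\roe{\bX})\ar[d,"\cong"]\\
 A_*\ar[r,"\varphi"] & B_*.
\end{tikzcd}
\]
If $A_*$ and $B_*$ are countable, then $\bX$ can be taken to be a discrete metric space of bounded geometry.
\end{theorem}

To our knowledge, it was not known that the kernel or the cokernel could be finite and non-zero under bounded geometry. Already the smallest choices of $\varphi$ give the following.

\begin{corollary}
For every $n\geq2$, each of the maps
\[
 \ZZ/n\to0,\qquad 0\to\ZZ/n,\qquad \ZZ\xrightarrow{\ n\ }\ZZ,
\]
placed in either degree, is the coarse assembly map of a metric space of bounded geometry. In particular, a coarse assembly map that is a rational isomorphism need not be injective, and need not be surjective.
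\end{corollary}

\subsection{Assembly maps of graphs and manifolds}
The metric spaces in Theorem~\ref{thm:main} are not constructed as geodesic spaces. We can pass to geodesic spaces at the price of extending both sides of the assembly map by the same group.

\begin{theorem}[cf.\ Section~\ref{sec:graphs}]\label{thm:graphs}
Let $A_*$ and $B_*$ be countable $\ZZ/2$-graded abelian groups. There is a connected graph $Y$ of degree at most $3$ with
\[
 \ker\mu_Y\cong A_*\quad\text{and}\quad\coker\mu_Y\cong B_*.
\]
The same holds for some connected complete Riemannian manifold of bounded geometry, in any given dimension $n\geq2$.
\end{theorem}

\subsection{Separating the two theories}
The K-theory of the Roe algebra of a space containing expanders is hard to compute, and we never attempt to do so directly. Instead, we show that it can be erased without affecting the coarse K-homology.

\begin{theorem}[cf.\ Sections~\ref{sec:half} and \ref{sec:fill}]\label{thm:kill}
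Let $Z$ be a connected one-ended graph of bounded degree. Then $Z$ is an undistorted induced subgraph of a connected one-ended graph $Z^+$ of bounded degree such that
\begin{enumerate}
\item $KX_*(Z)\to KX_*(Z^+)$ is an isomorphism;
\item $K_*(\roe Z)\to K_*(\roe{Z^+})$ is zero.
\end{enumerate}
\end{theorem}

To build $Z^+$, we take the half-space $Z\times\NN$ and replace each vertex of positive height by an expander. Neighbouring expanders are joined by matchings that create no short cycles. The constant functions on the expanders span a copy of the half-space inside the Roe algebra, and this kills the K-theory of $\roe Z$. The Rips complexes, on the other hand, only see a one-dimensional complex attached to $Z$. Its contribution can be computed and then cancelled exactly by attaching discs.

Since $Z^+$ is again a connected one-ended graph, the construction can be repeated. Each step kills the unknown analytic classes created by the previous one, so that both theories can be computed in the limit. In this respect the argument resembles the Kan--Thurston construction of aspherical spaces with prescribed homology \cite{KT}.

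The averaging over expander fibres is not new. It was used by Zhang \cite{Zhang} to disprove embedding rigidity, and in \cite{OAI1} to kill an index class. Appendix~\ref{sec:comparison} explains what we take from these works and from \cite{KSV}.

\begin{notation}
We let $\NN=\{0,1,\dots\}$. A \emph{space} is a uniformly locally finite coarse space $\bX=(X,\CE)$, not necessarily coarsely connected. A \emph{map} of spaces is a controlled finite-to-one function. A \emph{graph} is a simplicial graph of bounded degree, possibly disconnected. It is regarded as a space via the extended path metric on its vertices, and as a one-dimensional complex when we take its locally finite K-homology $\Klf_*$. A subgraph is \emph{undistorted} if its inclusion is a bi-Lipschitz embedding for the two path metrics. Lastly, $\CH$ is a separable infinite-dimensional Hilbert space.
\end{notation}

\section{Coarse geometric preliminaries}\label{sec:prelim}

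\subsection{The two homology theories}
We form Roe algebras on the module $\ell^2(X;\CH)$. Thus $\cp{\bX}$ is the closure of the operators of controlled propagation, and $\roe{\bX}$ is the closure of those whose matrix entries are also compact. The latter is an ideal in the former. We refer to \cite[Sections 6--8]{MV} for these algebras and their functoriality.

In a \emph{pair} $(\bX,A)$, the subset $A$ always carries the induced coarse structure. Let $\roe{A\subseteq\bX}$ be the ideal of $\roe{\bX}$ generated by the operators supported on $A$, and write
\[
 KC_*(\bX,A)\coloneqq K_*\bigl(\roe{\bX}/\roe{A\subseteq\bX}\bigr).
\]
In particular, $KC_*(\bX)=K_*(\roe{\bX})$. Let $P_E(X)$ be the Rips complex of a symmetric entourage $E\in\CE$ containing the diagonal, and let $P_E(A)$ be its full subcomplex on $A$. The coarse K-homology is
\[
 KX_*(\bX,A)\coloneqq\colim_{E}\Klf_*\bigl(P_E(X),P_E(A)\bigr).
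\]

Both $KX_*$ and $KC_*$ are coarse homology theories. See \cite{HRY,HR95,WY20} for metric spaces and \cite{BE,BEassembly} for general coarse spaces. We record the properties that we need.

\begin{proposition}\label{prop:axioms}
Let $h_*$ be $KX_*$ or $KC_*$.
\begin{enumerate}
\item Close maps induce the same homomorphism.
\item Pairs and triples have natural long exact sequences.
\item\label{ax:exc} Suppose that $X=A\cup B$, and that the coarse structure of $\bX$ is generated by a coarse structure on $A$ and one on $B$. Then $h_*(B,A\cap B)\to h_*(\bX,A)$ is an isomorphism.
\item\label{ax:flasque} Suppose that $\bX$ is \emph{flasque}. That is, there is a map $s\colon X\to X$ close to the identity, with equi controlled powers, such that $\bigcap_js^j(X)=\emptyset$. Then $h_*(\bX)=0$.
\item\label{ax:htpy} Suppose that $X$ is an extended metric space, that $s\colon X\to X$ and $\delta\colon X\to\NN$ are $1$-Lipschitz, and that $s$ is close to the identity. Suppose also that $s$ fixes $A=\delta^{-1}(0)$ pointwise, that it decreases $\delta$ by one elsewhere, and that $x\mapsto s^{\delta(x)}(x)$ is finite-to-one. Then $h_*(X,A)=0$.
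\item\label{ax:cont} If $\CE$ is a directed union of coarse structures $\CE_i$ on $X$, then $h_*(X,\CE)=\colim_ih_*(X,\CE_i)$.
\end{enumerate}
The assembly map is a natural transformation $\mu\colon KX_*\to KC_*$ compatible with the long exact sequences. It is an isomorphism for extended metric spaces of finite asymptotic dimension \cite{Yu98,BEassembly}.
\end{proposition}

\begin{remark}
Item~\ref{ax:htpy} is coarse homotopy invariance, applied to $(x,j)\mapsto s^j(x)$ with $0\leq j\leq\delta(x)$. Item~\ref{ax:cont} is immediate from the definitions and the continuity of K-theory.

In \ref{ax:exc}, the given structure on $B$ may be smaller than the induced one. This is harmless, because a chain of generating entourages that starts outside $A$ only uses entourages of $B$ until it reaches $A\cap B$. Hence the controlled thickenings of $A$ cut out those of $A\cap B$ in $B$, and each entourage of $\bX$ agrees with one of $B$ outside such a thickening. It follows that the two quotient algebras coincide, and so do the two systems of Rips complexes relative to thickenings.
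\end{remark}

We shall mostly apply \ref{ax:exc} to a graph that is the union of subgraphs $A$ and $B$. In that case, replacing the excursions of a path into $B$ by paths in $A\cap B$ shows that
\begin{equation}\label{eq:undistorted}
 A\cap B\text{ undistorted in }B\ \Longrightarrow\ A\text{ undistorted in }A\cup B.
\end{equation}

\subsection{Pairs of large girth}
\begin{definition}\label{def:girth}
Let $A$ be a set of vertices of a countable graph $G$. A \emph{neighbourhood sequence} for $A$ is an increasing sequence of induced subgraphs $G_R\supseteq A$, $R\in\NN$, such that each $G_R$ lies within bounded distance of $A$ and each bounded neighbourhood of $A$ lies in some $G_R$. The pair $(G,A)$ has \emph{large girth} if, for every $\ell$, some bounded neighbourhood of $A$ contains all the cycles of length at most $\ell$.
\end{definition}

\begin{lemma}\label{lem:girth}
If $(G,A)$ has large girth and $(G_R)_R$ is a neighbourhood sequence for $A$, then the inclusion of $G$ in its Rips complexes induces an isomorphism
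\[
 \colim_R\Klf_*(G,G_R)\cong KX_*(G,A).
\]
\end{lemma}
\begin{proof}
Let $P$ be the Rips complex of $G$ at scale $r\geq1$, and let $P_R$ be its full subcomplex on $G_R$. Since $A$ is coarsely dense in $G_R$, the group $KX_*(G,A)$ is the colimit of $\Klf_*(P,P_R)$ over $r$ and $R$. By excision, $\Klf_*(G,G_R)=\Klf_*(G\cup P_R,P_R)$. It is therefore enough to fix $r$ and prove that $\colim_R\Klf_*(P,G\cup P_R)=0$.

Take $R$ so large that the ball of radius $2r$ about any vertex outside $G_R$ spans a tree. Let $Q$ be the union of $G$ and of all closed simplices of $P$ with a vertex outside $G_R$. For a simplex $\tau$ of $Q$, the union $T_\tau$ of the geodesics between its vertices is a subtree of $G$ of diameter at most $r$, and it contains $T_{\tau'}$ for each face $\tau'$. Induction on skeleta gives a retraction $\psi\colon Q\to G$ with $\psi(\tau)\subseteq T_\tau$.

Both $\tau$ and $T_\tau$ lie in the simplex of $P$ spanned by $T_\tau$, so $\psi$ is linearly homotopic in $P$ to the inclusion. The homotopy is proper and stationary on $G$. It keeps $Q\cap P_R$ inside $P_{R'}$ whenever $G_{R'}$ contains the $r$-neighbourhood of $G_R$. Hence the inclusion
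\[
 \bigl(Q,\,Q\cap(G\cup P_R)\bigr)\longrightarrow(P,\,G\cup P_{R'})
\]
induces zero on $\Klf_*$. By excision, its source has the same $\Klf_*$ as $(P,G\cup P_R)$.
\end{proof}

Recall that for a pair of graphs, $\Klf_1(G,G_R)$ and $\Klf_0(G,G_R)$ are naturally the kernel and the cokernel of the cellular boundary map
\begin{equation}\label{eq:cellular}
 \partial\colon\prod_{\text{edges not in }G_R}\ZZ\longrightarrow\prod_{\text{vertices not in }G_R}\ZZ .
\end{equation}

\subsection{Three lemmas on graphs}
The first lemma is a standard consequence of an argument of Sekanina \cite{Sek}.

\begin{lemma}\label{lem:rays}
The vertices of a connected infinite graph can be partitioned into injective sequences $(x_0,x_1,\dots)$ with $d(x_i,x_{i+1})\leq3$.
\end{lemma}
\begin{proof}
The vertices of a finite tree can be listed with steps of length at most $3$, starting at any given $v$ and ending within distance $1$ of $v$. Indeed, remove an edge $vw$. By induction, list the side of $v$ starting at $v$, and append the reverse of such a list for the side of $w$.

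Now choose a maximal family of disjoint one-sided infinite simple paths. By K\"onig's lemma the family is non-empty, and the components of its complement are finite. Assign each component to an adjacent vertex on one of the paths. Each such vertex, together with its components, spans a finite connected graph. List these graphs as above using spanning trees, and concatenate the lists along each path.
\end{proof}

We call such a partition a \emph{ray partition}.

\begin{lemma}\label{lem:paths}
In a connected one-ended graph $Z$, one can choose simple paths $\beta(y,y')$ between all pairs of vertices so that:
\begin{enumerate}
\item the length of $\beta(y,y')$ is bounded in terms of $d(y,y')$;
\item every vertex is avoided by $\beta(y,y')$ whenever both $y$ and $y'$ lie outside a suitable finite set.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B_n$ be the open ball of radius $n$ about a fixed vertex, so that $B_0=\emptyset$. Put $d=d(y,y')$. Take the largest $n\leq d$ such that $y$ and $y'$ are joined in $Z\smallsetminus B_n$, and let $\beta(y,y')$ be a shortest path joining them there. If $y\notin B_{2d}$, this path has length $d$. Only finitely many pairs at distance $d$ remain, which proves (i).

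For (ii), fix $m$. The unique infinite component of $Z\smallsetminus B_m$ is cofinite. Suppose that $y$ and $y'$ lie in it, and outside $B_{2m}$. If $d\geq m$, then $n\geq m$. If $d<m$, then the path has length $d$. In both cases it avoids $B_m$.
\end{proof}

The last lemma is proved in \cite[Section 3]{Zhang} when $\Gamma$ itself has large girth. The same switching argument gives the form we need.

\begin{lemma}\label{lem:matching}
For all $\Delta,g\geq1$ there is $n_0$ with the following property. Let $\Gamma$ be a graph of degree at most $\Delta$, and let $A,B$ be disjoint sets of $n\geq n_0$ vertices each, with no edges between them. Then there is a perfect matching $M$ between $A$ and $B$ such that no cycle of length at most $g$ in $\Gamma\cup M$ uses an edge of $M$.
\end{lemma}
\begin{proof}
Let $c$ bound the size of balls of radius $g$ in graphs of degree at most $\Delta+1$, and put $n_0=3c+1$. Take a partial matching $M$ of maximal size satisfying the condition on cycles, and measure distances in $\Gamma\cup M$. Suppose that $a\in A$ and $b\in B$ are unmatched. By maximality, all unmatched vertices of $B$ are within distance $g$ of $a$, so $|M|>2c$. Some edge $a'b'\in M$, with $a'\in A$, thus has both ends at distance more than $g$ from $a$ and $b$. Replace it by $ab'$ and $a'b$.

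Suppose that a cycle of length at most $g$ uses a new edge. Deleting the new edges from it leaves one or two paths, and none of these joins $\{a,b\}$ to $\{a',b'\}$. So one of them joins $a'$ to $b'$. Together with $a'b'$ it forms a cycle of length at most $g$ in $\Gamma\cup M$, which is excluded. The larger matching therefore satisfies the condition too, a contradiction.
\end{proof}

\section{Half-spaces with expander fibres}\label{sec:half}
In this section and the next, $Z$ is a fixed connected one-ended graph.

\subsection{Definition and geometric properties}
Fix a ray partition of $Z$, and let $\sigma\colon Z\to Z$ send each vertex to its successor. Then $\sigma$ is injective, $d(x,\sigma x)\leq3$, and each $y\in Z$ equals $\sigma^tx$ for only finitely many pairs $(x,t)$.

Let $W$ be the graph on $Z\times\NN$ in which $(x,t)$ is joined to $(x',t)$ whenever $x$ and $x'$ are adjacent, and $(x,t+1)$ is joined to its \emph{parent} $(\sigma x,t)$. We call $t$ the \emph{level} of $(x,t)$. The shift $(x,t)\mapsto(x,t+1)$ preserves edges and moves points by at most $4$, so $W$ is flasque.

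Let $H_0$ be a single vertex. For $t\geq1$, let $p_t$ be the $t$-th odd prime, and let $H_t$ be the Cayley graph of $\SL_2(\ZZ/p_t)$ with respect to
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
These graphs are connected and have degree at most $4$. Their girth tends to infinity \cite{Mar}. By Selberg's theorem, the non-zero eigenvalues of their Laplacians are bounded away from zero \cite[Section 4.4]{Lub}. Bertrand's postulate gives
\begin{equation}\label{eq:ratio}
 |H_t|\leq|H_{t+1}|\leq24\,|H_t|.
\end{equation}

We now define a graph $G$. For each vertex $w\in W$ of level $t$ take a copy $F_w$ of $H_t$, the \emph{fibre} over $w$. Enumerate the edges $ww'$ of $W$, with $|F_w|\leq|F_{w'}|$. For each of them in turn, add a perfect matching between $F_w$ and a subset of $F_{w'}$. All degrees remain at most $\Delta=4+\deg W$. By Lemma~\ref{lem:matching}, there is a function $g(t)\to\infty$ for which we can arrange that a matching with $w$ of level $t$ creates no cycle of length at most $g(t)$ at the moment it is added. For small $t$ we take $g(t)=0$ and use any matching.

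Let $\pi\colon G\to W$ be the projection, and let $G_R$ be the subgraph induced on the levels $0,\dots,R$. We identify $G_0$ with $Z$.

We also choose a spanning forest $T\subseteq G$. It consists of a spanning tree of each fibre and, for each $w$ of positive level, one edge from $F_w$ to the fibre over the parent of $w$. Each component of $T$ contains exactly one vertex $y$ of $Z$, its \emph{root}. It consists of the fibres over the $(x,t)$ with $\sigma^tx=y$, and is therefore finite.

\begin{lemma}\label{lem:G}
The following hold.
\begin{enumerate}
\item $Z$ is undistorted in $G$.
\item The level does not increase along the path in $T$ from a vertex of $G_R$ to its root, and the length of this path is bounded in terms of $R$.
\item $(G_R)_R$ is a neighbourhood sequence for $Z$, and $(G,Z)$ has large girth.
\end{enumerate}
\end{lemma}
\begin{proof}
Sending $F_{(x,t)}$ to $x$ is a $3$-Lipschitz retraction onto $Z$, which proves (i). The path in (ii) descends through one fibre in each level, so its length is at most $|H_0|+\dots+|H_R|$. As the level is $1$-Lipschitz, this also shows that $(G_R)_R$ is a neighbourhood sequence.

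Finally, consider a cycle disjoint from $G_R$. If it lies in one fibre, its length is at least the girth of some $H_t$ with $t>R$. Otherwise it was created by one of the matchings, and its length exceeds $g(t)$ for some $t>R$. Given $\ell$, there is thus an $R$ such that all cycles of length at most $\ell$ meet $G_R$, and hence lie in $G_{R+\ell}$.
\end{proof}

\subsection{The averaging isometry}
Let $\xi_w\in\ell^2(G)$ be the normalized indicator function of $F_w$, and define an isometry
\[
 V\colon\ell^2(W;\CH)\to\ell^2(G;\CH),\qquad V(\delta_w\otimes\eta)=\xi_w\otimes\eta.
\]
The fibres are not uniformly bounded, so $V$ is not a controlled operator in the sense of \cite{MV}, and it covers no coarse map. It nevertheless preserves Roe algebras, as in \cite{Zhang,OAI1}.

\begin{lemma}\label{lem:V}
$\Ad(V)$ maps $\roe W$ into $\roe G$.
\end{lemma}
\begin{proof}
The direct sum of the Laplacians of the fibres has propagation one, and $0$ is isolated in its spectrum. The projection onto its kernel is $P\coloneqq VV^*$, so $P\in\cp G$.

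Partition the edges of $W$ into finitely many matchings. Each matching defines a partial isometry $u$ that exchanges the two ends of each of its edges. Every operator on $\ell^2(W;\CH)$ with finite propagation and compact entries is a finite sum of products $fu_1\cdots u_k$, where $f\in\ell^\infty(W;\CK(\CH))$ and the $u_i$ are of this form. We have $VfV^*=(f\circ\pi)P\in\roe G$. Since $\Ad(V)$ is multiplicative, it remains to check that $VuV^*\in\cp G$.

Let $\tilde u$ be the partial isometry that exchanges the ends of the edges of $G$ lying over the matching of $u$. It has propagation one. If $ww'$ is an edge of that matching and $|F_w|\leq|F_{w'}|$, then
\[
 \langle\tilde u\xi_w,\xi_{w'}\rangle=\bigl(|F_w|/|F_{w'}|\bigr)^{1/2}\geq\tfrac15
\]
by \eqref{eq:ratio}. Hence $u=c\,V^*\tilde uV$ for a bounded scalar function $c$ on $W$, and $VuV^*=(c\circ\pi)P\tilde uP\in\cp G$.
\end{proof}

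\begin{corollary}\label{cor:zero}
The inclusion induces the zero map $KC_*(Z)\to KC_*(G)$.
\end{corollary}
\begin{proof}
The fibres of level $0$ are points. The inclusion $\roe Z\to\roe G$ is thus the composition of the inclusion $\roe Z\to\roe W$ with $\Ad(V)$. Since $W$ is flasque, $KC_*(W)=0$.
\end{proof}

\section{Restoring the coarse K-homology}\label{sec:fill}
The relative group $KX_1(G,Z)$ is very large. We now find an explicit family of loops that accounts for all of it, and fill these loops with discs.

\subsection{A family of loops}
Let $I$ be the set of edges of $G$ that lie neither in $T$ nor in $Z$, each with a fixed orientation. For $e\in I$, let $y_e$ and $y_e'$ be the roots of its two ends. Let $\alpha_e$ be the walk that goes from $y_e$ to $e$ in $T$, crosses $e$, and goes to $y'_e$ in $T$. It has length at least $2$, and it meets $Z$ only at its ends. We close it up with the path $\beta_e=\beta(y'_e,y_e)$ of Lemma~\ref{lem:paths}.

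\begin{lemma}\label{lem:loops}
The length of $\beta_e$ is bounded in terms of the length of $\alpha_e$. Each vertex of $G$ lies on only finitely many of the loops $\alpha_e\beta_e$.
\end{lemma}
\begin{proof}
The first claim follows from Lemmas~\ref{lem:G}(i) and \ref{lem:paths}(i). Each component of $T$ is finite, so it meets finitely many edges. Hence each vertex lies on finitely many $\alpha_e$, and the maps $e\mapsto y_e$ and $e\mapsto y'_e$ are finite-to-one. By Lemma~\ref{lem:paths}(ii), each vertex then lies on finitely many $\beta_e$.
\end{proof}

Add at most three stationary steps to $\beta_e$, so that $\alpha_e\beta_e$ has length $4n_e$ for some integer $n_e\geq1$. Let $D_e$ be the square grid on $\{0,\dots,n_e\}^2$, and let $C_e$ be its boundary cycle. Parametrize the loop by $C_e$, in such a way that $\beta_e$ corresponds to an arc $J_e$ starting at the corner $(0,0)$. Write
\[
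 J\subseteq C\subseteq D
\]
for the disjoint unions of these graphs over $e\in I$. The loops define a $1$-Lipschitz map $\gamma\colon C\to G$ with $\gamma^{-1}(Z)=J$. It is finite-to-one by Lemma~\ref{lem:loops}, and it is at most $6$-to-one on each $C_e$.

\begin{lemma}\label{lem:basis}
The map $\gamma_*\colon KX_*(C,J)\to KX_*(G,Z)$ is an isomorphism.
\end{lemma}
\begin{proof}
Every cycle of $C$ meets $J$, so $(C,J)$ has large girth. By Lemma~\ref{lem:G}(ii), the subgraphs $C^R=\gamma^{-1}(G_R)$ form a neighbourhood sequence for $J$. By Lemma~\ref{lem:girth}, it is enough to show that $\Klf_*(C,C^R)\to\Klf_*(G,G_R)$ is an isomorphism for every $R$.

Each component of $T$ is a finite tree that meets $G_R$ in a non-empty subtree. The boundary map \eqref{eq:cellular} therefore restricts to an isomorphism on the chains supported on $T$. It follows that $\Klf_0(G,G_R)=0$, and that reading off the remaining coefficients is an isomorphism
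\[
 \Klf_1(G,G_R)\cong\prod_{e\in I,\ e\not\subseteq G_R}\ZZ.
\]
On the other hand, $C\smallsetminus C^R$ is a disjoint union of open intervals, one for each $e\in I$ with $e\not\subseteq G_R$. The image of the interval indexed by $e$ crosses $e$ once and otherwise lies in $T$. Thus $\Klf_0(C,C^R)=0$, and in degree one $\gamma_*$ is the identity of the above product.
\end{proof}

\begin{lemma}\label{lem:discs}
$KX_*(D,J)=0$.
\end{lemma}
\begin{proof}
Two vertices of $C_e$ at distance $r$ in $D_e$ are at distance at most $2r$ in $C_e$. In particular, $C$ is undistorted in $D$. Suppose that both vertices lie in $J_e$. Either they are at distance at most $2r$ in $J_e$, or $\alpha_e$ has length at most $2r$. In the second case, Lemma~\ref{lem:loops} bounds the length of $J_e$ in terms of $r$. So the coarse structure that $D$ induces on $J$ is that of the graph $J$.

Let $O$ be the set of corners $(0,0)$. Apply Proposition~\ref{prop:axioms}\ref{ax:htpy} to $J$, moving one step towards $O$. Apply it also to $D$, with $\delta(a,b)=\max\{a,b\}$ and $s$ lowering each positive coordinate by one. We obtain $KX_*(J,O)=0=KX_*(D,O)$, and the claim follows.
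\end{proof}

\subsection{Attaching the discs}
Gluing $D$ to $G$ along $\gamma$ would destroy bounded geometry, because there is no uniform bound on the number of loops through a vertex. We therefore first move the loops to different heights.

Choose distinct integers $i_e\geq1$ for $e\in I$. For $v\in G$, let $m(v)$ be the largest $i_e$ with $v\in\gamma(C_e)$, or $0$ if there is none. Start with the subgraph of the Cartesian product $G\times\NN$ induced on
\[
 \{(v,i)\mid 0\leq i\leq m(v)\}.
\]
Add a disjoint copy of $C$, and join each $u\in C_e$ to $(\gamma(u),i_e)$ by an edge. Call the result $G'$, identify $G$ with $G\times\{0\}$, and put
\[
 Z^+\coloneqq G'\cup_CD .
\]
Each $(v,i)$ receives at most $6$ edges from $C$, so $Z^+$ has bounded degree.

\begin{proof}[Proof of Theorem~\ref{thm:kill}]
Let $\rho\colon G'\to G$ be given by $\rho(v,i)=v$ and $\rho|_C=\gamma$. It is a $1$-Lipschitz finite-to-one retraction, so $G$ is undistorted in $G'$. In turn, $G'$ is undistorted in $Z^+$ by \eqref{eq:undistorted}. With Lemma~\ref{lem:G}(i), this shows that $Z$ is undistorted in $Z^+$. It is clearly an induced subgraph.

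Send $(v,i)$ to the root of $v$, and all of $D_e$ to $y_e$. This is a retraction of the vertex set of $Z^+$ onto $Z$ whose fibres are finite and connected. Since $Z$ is connected and one-ended, so is $Z^+$.

Assertion (ii) follows from Corollary~\ref{cor:zero}, because the inclusion factors through $G$.

For (i), put $Z'=\rho^{-1}(Z)$, so that $Z'\cap C=J$. Define $s$ and $\delta$ on $G'$ by
\begin{align*}
 s(v,i)&=(v,\max\{i-1,0\}), & \delta(v,i)&=i,\\
 s(u)&=(\gamma(u),i_e), & \delta(u)&=i_e+1\qquad(u\in C_e).
\end{align*}
They satisfy the hypotheses of Proposition~\ref{prop:axioms}\ref{ax:htpy}, both on $G'$ and on its subspace $Z'$. Hence $KX_*(G',G)=0=KX_*(Z',Z)$, and $\rho$ induces an isomorphism $KX_*(G',Z')\cong KX_*(G,Z)$.

Now consider the inclusion of triples
\[
 (D,C,J)\longrightarrow(Z^+,G',Z').
\]
The map $KX_*(C,J)\to KX_*(G',Z')$ is an isomorphism by Lemma~\ref{lem:basis}, since $\rho|_C=\gamma$. The map $KX_*(D,C)\to KX_*(Z^+,G')$ is an isomorphism by excision. The five lemma and Lemma~\ref{lem:discs} give $KX_*(Z^+,Z')=0$. As $KX_*(Z',Z)=0$, we conclude that $KX_*(Z^+,Z)=0$.
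\end{proof}

\section{Assembly maps of coarse spaces}\label{sec:spaces}

\subsection{Colimits of graphs}
The degree grows each time Theorem~\ref{thm:kill} is applied, so we cannot simply take the union of the resulting graphs. The next lemma provides a substitute. Its proof makes essential use of coarsely disconnected spaces.

\begin{lemma}\label{lem:colim}
Let $\Lambda$ be a directed poset in which each element has finitely many predecessors. Let $(X_\lambda)_{\lambda\in\Lambda}$ be connected infinite graphs such that $X_\nu$ is a subgraph of $X_\lambda$ for $\nu\leq\lambda$. Then there are a coarsely connected space $\bX$ and maps $X_\lambda\to\bX$, compatible up to closeness, that induce isomorphisms
\[
 \colim_\lambda KX_*(X_\lambda)\cong KX_*(\bX)
 \quad\text{and}\quad
 \colim_\lambda KC_*(X_\lambda)\cong KC_*(\bX).
\]
The coarse structure of $\bX$ contains a flasque coarse structure on the same set. If $\Lambda$ is countable, then $\bX$ is a discrete metric space of bounded geometry.
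\end{lemma}
\begin{proof}
Let $X$ be the disjoint union of the vertex sets of the $X_\lambda$. Choose a ray partition of each $X_\lambda$, and let $\Gamma$ be the graph on $X$ that joins consecutive points of these rays. It is a disjoint union of copies of $\NN$, so it is flasque. Let $\Gamma_\lambda$ be obtained from $\Gamma$ by adding
\begin{itemize}
\item the edges of $X_\nu$, for all $\nu\leq\lambda$;
\item an edge from each vertex of $X_\nu$ to its copy in $X_{\nu'}$, for all $\nu<\nu'\leq\lambda$.
\end{itemize}
Each $\Gamma_\lambda$ has bounded degree, and these graphs increase with $\lambda$. Let $\bX$ be the set $X$ with the union of their coarse structures. It is uniformly locally finite and coarsely connected.

One component of $\Gamma_\lambda$ is $\bigsqcup_{\nu\leq\lambda}X_\nu$. The inclusions define a $3$-Lipschitz retraction of it onto $X_\lambda$ that moves points by at most one, so this component is coarsely equivalent to $X_\lambda$. The other components are rays, and their union is flasque. By Proposition~\ref{prop:axioms}\ref{ax:exc} and \ref{ax:flasque}, the map $X_\lambda\to\Gamma_\lambda$ is an isomorphism in both theories. For $\nu\leq\lambda$, the two maps $X_\nu\to\Gamma_\lambda$ through $\Gamma_\nu$ and through $X_\lambda$ are close. The isomorphisms now follow from Proposition~\ref{prop:axioms}\ref{ax:cont}.

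If $\Lambda$ is countable, choose a cofinal sequence $\lambda_1\leq\lambda_2\leq\cdots$. Give length $k$ to the edges that first appear in $\Gamma_{\lambda_k}$. The resulting path metric on $X$ induces the coarse structure of $\bX$.
\end{proof}

\subsection{A topological model for the homomorphism}
We write $\widetilde K_*$ for the reduced K-homology of CW-complexes, with compact supports.

\begin{lemma}\label{lem:moore}
For every $\varphi\colon A_*\to B_*$ there are an infinite simplicial complex $\Sigma$ and a non-empty connected subcomplex $L$ such that the map
\[
 \widetilde K_{*-1}(\Sigma)\longrightarrow\widetilde K_{*-1}(\Sigma\cup_L\operatorname{Cone}L)
\]
is isomorphic to $\varphi$. If $A_*$ and $B_*$ are countable, $\Sigma$ can be taken to be countable.
\end{lemma}
\begin{proof}
Let $M_A=M(A_0,2)\vee M(A_1,3)$ be a wedge of Moore spaces built from free resolutions, and define $M_B$ likewise. Then $\widetilde K_*(M_A)\cong A_*$ and $\widetilde K_*(M_B)\cong B_*$. A lift of $\varphi$ to the resolutions gives a map $f\colon M_A\to M_B$ that induces $\varphi$. The Puppe sequence of $f$ contains the cofibre sequence $C_f\to SM_A\to SM_B$, where $S$ denotes suspension and the second map is $Sf$ up to sign. Replace the first map, up to homotopy equivalence, by an inclusion $L\subseteq\Sigma$ of simplicial complexes, and use Bott periodicity. To make $\Sigma$ infinite, attach a half-line. All these steps preserve countability.
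\end{proof}

For a finite simplicial complex $\lambda$ with vertex set $\lambda^0$, let
\[
 \CO(\lambda)\coloneqq\{a\in\NN^{\lambda^0}\mid\text{the support of $a$ is empty or a simplex of }\lambda\},
\]
with an edge between points at $\ell^1$-distance one. Passing through the coordinatewise minimum shows that its path metric is the $\ell^1$-metric. Hence inclusions of complexes induce isometric embeddings. If $\lambda$ is connected and non-empty, then $\CO(\lambda)$ is one-ended.

The graph $\CO(\lambda)$ is coarsely equivalent to the Euclidean cone over $\lambda$. By the computation of Higson and Roe for such cones \cite{HR95}, there are isomorphisms
\begin{equation}\label{eq:cones}
 \widetilde K_{*-1}(\lambda)\cong KX_*(\CO(\lambda))\xrightarrow[\cong]{\ \mu\ }KC_*(\CO(\lambda)),
\end{equation}
natural with respect to inclusions.

\subsection{The realization theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
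Take $L\subseteq\Sigma$ as in Lemma~\ref{lem:moore}, and fix a vertex $o\in L$. Let $\Lambda$ be the set of finite subcomplexes $\lambda\subseteq\Sigma$ such that $\lambda\cap L$ is connected and contains $o$. It is directed, it is cofinal among the finite subcomplexes, and it has no maximal element. Put
\[
 Y_\lambda=\CO(\lambda)\quad\text{and}\quad S_\lambda=\CO(\lambda\cap L).
\]
We regard all of these as sets of finitely supported functions on the vertices of $\Sigma$. By recursion on $\lambda$, define
\[
 Z_\lambda\coloneqq S_\lambda\cup\bigcup_{\nu\in\Lambda,\ \nu\subsetneq\lambda}N_\nu,\qquad
 N_\lambda\coloneqq Z_\lambda^+,\qquad
 X_\lambda\coloneqq Y_\lambda\cup N_\lambda .
\]
Here $Z_\lambda^+$ is given by Theorem~\ref{thm:kill}, using a fresh set of new vertices for each $\lambda$. That theorem applies because $Z_\lambda$ is a finite union of connected one-ended graphs that all contain the ray $\CO(\{o\})$, and so is itself connected and one-ended. Let $\bX$ be the space that Lemma~\ref{lem:colim} associates with the graphs $X_\lambda$. If $A_*$ and $B_*$ are countable, it is a discrete metric space of bounded geometry.

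\smallskip
\emph{The coarse K-homology.} List the $\nu\in\Lambda$ contained in $\lambda$ in an order that refines inclusion. Then $X_\lambda$ is obtained from $Y_\lambda$ by adding the graphs $N_\nu$ one at a time. If $U$ is the graph built before $N_\nu$ is added, then $U\cap N_\nu=Z_\nu$. By \eqref{eq:undistorted}, $U$ is undistorted in $U\cup N_\nu$. Excision and Theorem~\ref{thm:kill}(i) give
\[
 KX_*(U\cup N_\nu,U)\cong KX_*(N_\nu,Z_\nu)=0.
\]
Hence $KX_*(Y_\lambda)\to KX_*(X_\lambda)$ is an isomorphism, and so is
\begin{equation}\label{eq:KX}
 \colim_\lambda KX_*(Y_\lambda)\longrightarrow KX_*(\bX).
\end{equation}

\smallskip
\emph{The K-theory of the Roe algebra.} If $\nu\subsetneq\lambda$, the inclusion $N_\nu\to N_\lambda$ factors through $Z_\lambda\to Z_\lambda^+$. Since $\Lambda$ has no maximal element, Theorem~\ref{thm:kill}(ii) yields
\[
 \colim_\lambda KC_*(N_\lambda)=0.
\]
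We have $Y_\lambda\cap N_\lambda=S_\lambda$, so $N_\lambda$ is undistorted in $X_\lambda$ by \eqref{eq:undistorted}. Taking the colimit of the long exact sequences of the pairs $(X_\lambda,N_\lambda)$ and using excision, we obtain
\[
 KC_*(\bX)\cong\colim_\lambda KC_*(X_\lambda,N_\lambda)\cong\colim_\lambda KC_*(Y_\lambda,S_\lambda).
\]
Let $\hat\lambda=\lambda\cup\operatorname{Cone}(\lambda\cap L)$. The graph $\CO(\hat\lambda)$ is the union of $Y_\lambda$ and the flasque graph $S_\lambda\times\NN$, which intersect in $S_\lambda$. Thus $KC_*(Y_\lambda,S_\lambda)\cong KC_*(\CO(\hat\lambda))$, and
\begin{equation}\label{eq:KC}
 KC_*(\bX)\cong\colim_\lambda KC_*(\CO(\hat\lambda)).
\end{equation}
Each isomorphism used here is induced by inclusions of pairs, and commutes with the natural maps from $\colim_\lambda KC_*(Y_\lambda)$.

\smallskip
\emph{The assembly map.} By naturality of $\mu$, the diagram
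\[
\begin{tikzcd}
 \colim KX_*(Y_\lambda)\ar[r,"\cong"]\ar[d,"\mu"',"\cong"] & KX_*(\bX)\ar[d,"\mu_{\bX}"] & \\
 \colim KC_*(Y_\lambda)\ar[r] & KC_*(\bX)\ar[r,"\cong"] & \colim KC_*(\CO(\hat\lambda))
\end{tikzcd}
\]
commutes. The marked isomorphisms are \eqref{eq:cones}, \eqref{eq:KX} and \eqref{eq:KC}. So $\mu_{\bX}$ is isomorphic to the composition of the bottom row, which is induced by the inclusions $\lambda\subseteq\hat\lambda$. By \eqref{eq:cones}, this composition is the map of Lemma~\ref{lem:moore}, and hence it is isomorphic to $\varphi$.
\end{proof}

\section{Assembly maps of graphs and manifolds}\label{sec:graphs}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Let $\bX$ be the metric space constructed above for the zero map $A_*\to B_*$. Its coarse structure is generated by countably many graphs, and hence by a sequence of matchings $M_1,M_2,\dots$ on $X$. Let $Y$ be the graph obtained from the disjoint rays $\{x\}\times\NN$, $x\in X$, by joining $(x,k)$ to $(x',k)$ with a new arc of length $k$ whenever $xx'\in M_k$. It is connected and has degree at most $3$.

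A path of length $r$ between vertices of $X\times\NN$ can only cross arcs with $k\leq r$. Conversely, if $xx'\in M_k$, then $(x,0)$ and $(x',0)$ are at distance at most $3k$. It follows that the subspace $X\times\{0\}\subseteq Y$ is $\bX$, and that the coarse structure induced on $X\times\NN$ is generated by those of $\bX$ and of the rays.

By excision, in both theories the pair $(Y,X\times\NN)$ has the groups of a disjoint union of arcs relative to their ends. Likewise, $(X\times\NN,X)$ has the groups of a disjoint union of rays relative to their origins. These spaces have asymptotic dimension at most one. By the five lemma,
\begin{equation}\label{eq:relative}
 \mu\colon KX_*(Y,X)\longrightarrow KC_*(Y,X)\quad\text{is an isomorphism.}
\end{equation}

We claim that the boundary map $KX_*(Y,X)\to KX_{*-1}(\bX)$ is zero. A cycle of length at most $\ell$ contains an arc with $k\leq\ell$, so $(Y,X)$ has large girth. Let $Y_R$ be the subgraph induced on the $R$-neighbourhood of $X$. By Lemma~\ref{lem:girth} and \eqref{eq:cellular}, each class in the image of the boundary map is represented by a locally finite $0$-chain on some $Y_R$. Moving vertices by at most $R$, we may assume that the chain is supported on $X$. The class then comes from the set $X$ with its discrete coarse structure. By Lemma~\ref{lem:colim}, the identity from this discrete space to $\bX$ factors through a flasque space. This proves the claim.

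By \eqref{eq:relative}, the boundary map for $KC_*$ is zero as well. We obtain a diagram with exact rows
\[
\begin{tikzcd}[column sep=1.8em]
 0\ar[r] & KX_*(\bX)\ar[r]\ar[d,"\mu_{\bX}"] & KX_*(Y)\ar[r]\ar[d,"\mu_Y"] & KX_*(Y,X)\ar[r]\ar[d,"\cong"] & 0\\
 0\ar[r] & KC_*(\bX)\ar[r] & KC_*(Y)\ar[r] & KC_*(Y,X)\ar[r] & 0.
\end{tikzcd}
\]
The snake lemma gives $\ker\mu_Y\cong A_*$ and $\coker\mu_Y\cong B_*$.

For the last assertion, replace each vertex of degree $j$ by a fixed $n$-sphere with $j$ open balls removed, with a metric that is a standard product near the boundary. Gluing these pieces according to the edges gives a connected complete manifold of bounded geometry. It is quasi-isometric to $Y$, so it has the same coarse assembly map.
\end{proof}

\begin{remark}
Our results concern the usual, reduced, Roe algebra. Lemma~\ref{lem:V} uses a spectral gap on $\ell^2(G)$, and gives no information about the maximal completion. We do not know which homomorphisms are maximal coarse assembly maps, nor which are coarse assembly maps of finitely generated groups.
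\end{remark}

\appendix
\section{Comparison with earlier constructions}\label{sec:comparison}

Section~\ref{sec:half} combines three existing ideas.

Zhang \cite{Zhang} places expanders of large girth over the vertices of a cycle, and joins them by matchings that preserve large girth. He shows that the fibrewise constant functions give a corner of the uniform Roe algebra isomorphic to that of the base. Lemma~\ref{lem:matching}, and its use in the definition of $G$, follow his construction.

In \cite{OAI1} the base is a sequence of discs. The fibres are congruence quotients of $\SL_3(\ZZ)$, trivial over the boundary and growing towards the centre. Averaging shows that the class of the boundary circles has index zero, and a winding cocycle shows that this class survives in coarse K-homology. The mechanism of Corollary~\ref{cor:zero} is the same, and Lemma~\ref{lem:V} is a variant of the transfer criterion proved there.

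Kitsios, Schick and Vigolo \cite{KSV} show that the averaging projection of a warped cone vanishes in K-theory by factoring through the Roe algebra of a half-line. The flasque graph $W$ plays this role here.

What the present paper adds is control of the whole of both groups. The base in Section~\ref{sec:half} is a half-space over an arbitrary one-ended graph, so all analytic classes die at once. Section~\ref{sec:fill} removes every new class in coarse K-homology. These two facts allow the iteration of Section~\ref{sec:spaces}, which yields the exact computations.

\end{document}
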